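\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}
\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
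\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\fm}{\mathfrak m}\newcommand{\fg}{\mathfrak g}
\newcommand{\sA}{\mathsf A}\newcommand{\sG}{\mathsf G}\newcommand{\sK}{\mathsf K}
\newcommand{\eps}{\varepsilon}\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\leg}[1]{\bigl(\tfrac{#1}{k}\bigr)}
\DeclareMathOperator{\Bl}{Bl}\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\ram}{ram}\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coFib}{coFib}\DeclareMathOperator{\GW}{GW}\DeclareMathOperator{\loc}{loc}

\title{Local epsilon factors of arithmetic schemes and the Bloch conductor formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

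\begin{document}

\begin{abstract}
We compute the local $\eps$-factor of the vanishing cohomology of any arithmetic scheme with proper singular locus over a local field of odd residue characteristic, in terms of a quadratic refinement of the Bloch intersection number. Over these fields, this strengthens the generalized Bloch conductor formula of Beraldo--Pippi.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conductor formula, conjectured by Bloch \cite{Bl} and proved in full by Beraldo--Pippi \cite{BP25}, computes the total dimension of the vanishing cohomology of an arithmetic scheme from its differential forms. The total dimension is the exponent of a finer invariant, the local $\eps$-factor. Here we compute the $\eps$-factor itself, sign included. The residue characteristic is assumed to be odd. There is no restriction on the dimension, on the singularities of the special fiber or on the ramification.

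\subsection{The $\eps$-factor formula}

\sssec{}
Let $K$ be a non-archimedean local field, for instance a finite extension of $\bQ_p$. Let $\cO$ be its ring of integers, $\pi$ a uniformizer and $k$ the residue field, of \emph{odd} cardinality $q$ and characteristic $p$. We write $s$ and $\eta$ for the two points of $S=\Spec\cO$, and $j:\eta\to S$ for the inclusion.

\sssec{}\label{hyp}
Let $f:X\to S$ be an arithmetic scheme: $X$ is regular, and $f$ is separated, flat, of finite type and of pure relative dimension $n=d-1$, with smooth generic fiber. We suppose that the non-smooth locus $Z\subseteq X_s$, taken with its reduced structure, is proper. For $\ell\neq p$, let $\Phi$ be the complex of $\ell$-adic vanishing cycles. The main theorem of \cite{BP25} gives
\begin{equation}\label{gBCF}
\dimtot H^*(X_{\bar s},\Phi)=-\Bl(X/S).
\end{equation}
Here $\dimtot$ is the rank plus the Swan conductor, and $\Bl(X/S)=(-1)^d\chi(X,L\Lambda^d\Omega_{X/S})$ is the Bloch intersection number, see \cite{KS}.

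\sssec{}
Let $\psi$ be an additive character of $K$ which is trivial on $\cO$ but not on $\pi^{-1}\cO$. Set
$$\bar\psi(x):=\psi(x/\pi)\quad(x\in k),\qquad \tau:=-\sum_{x\in k}\bar\psi(-x^2/2).$$
For a virtual Galois representation $V$, let $\eps_0(V,\psi)=\eps(V,\psi,dx)\det(-\on{Frob},V^I)$ be the local constant of \cite{De73}. The measure $dx$ gives $\cO$ volume $1$, and uniformizers correspond to geometric Frobenius elements. If $\omega_{\mathsf t}$ is the unramified character $\on{Frob}\mapsto\mathsf t$, then $\eps_0(V\otimes\omega_{\mathsf t},\psi)=\mathsf t^{\dimtot V}\eps_0(V,\psi)$.

\sssec{}
Locally, $L\Lambda^d\Omega_{X/S}$ is a Koszul complex, hence it is self-dual. In Section \ref{sec:e} we push this duality forward to $k$. The result is the \emph{quadratic Bloch number}
$$e(X/S)\in\GW(k),$$
a virtual quadratic form of rank $(-1)^d\Bl(X/S)$. Let $\det e(X/S)\in k^\times/k^{\times2}$ be its determinant.

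\begin{mainthm}\label{thm:main}
For every $X/S$ as in Section \ref{hyp} and every $\ell\ne p$,
$$
\eps_0\bigl(H^*(X_{\bar s},\Phi)\otimes\omega_{\mathsf t},\psi\bigr)
=\Bigl(\frac{\det e(X/S)}{k}\Bigr)\cdot\bigl(-\tau^{d}\,\mathsf t\bigr)^{-\Bl(X/S)},
$$
where $\leg{\cdot}$ is the Legendre symbol.
\end{mainthm}

Comparing the exponents of $\mathsf t$ gives \eqref{gBCF}, which is not used in the proof. In the proper case, the triangle of vanishing cycles turns the theorem into a refinement of the original formula of Bloch.

\begin{cor}
If $X/S$ is a proper arithmetic scheme, then
$$
\eps_0\bigl(H^*(X_{\bar\eta},\bQ_\ell),\psi\bigr)
=\det\bigl(-\on{Frob},H^*(X_{\bar s},\bQ_\ell)\bigr)\cdot
\Bigl(\frac{\det e(X/S)}{k}\Bigr)\cdot(-\tau^d)^{-\Bl(X/S)}.
$$
\end{cor}

For example, let $p\geq5$ and let $X$ be the elliptic curve $y^2=x^3+\pi$. Then $e(X/S)$ is a hyperbolic plane and we find $\eps_0(H^1)=\leg{-1}q^2$, in agreement with the known root number for Kodaira type II.

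\begin{rmk}
The closest earlier results are the following.
\begin{itemize}
\item In relative dimension $0$, the $\eps$-factor is essentially a Langlands constant. It is described by Deligne's theorem on orthogonal representations \cite{De76} and by Saito \cite{Sa95}.
\item In \cite{Sa93}, Saito computes $\eps$-factors for tame degenerations with normal crossings. In \cite{Sa13} he conjectures, and proves in several cases, a comparison between the Stiefel--Whitney class of $\ell$-adic cohomology and the Hasse--Witt class of de Rham cohomology. It concerns even relative dimension.
\item In \cite[Theorem 1.1]{Ta}, Takeuchi proves a formula of the shape of Theorem \ref{thm:main} for \emph{isolated} singularities in \emph{equal} characteristic. Our statement is modeled on his.
\item In \cite{LPS,Az}, one finds conductor formulas in Grothendieck--Witt groups for homogeneous and quasi-homogeneous singularities.
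\end{itemize}
The main content of Theorem \ref{thm:main} lies in mixed characteristic. There it covers wild non-isolated singularities in every relative dimension, including the odd ones, where the root number is symplectic. The scheme $X$ need not be a hypersurface or a zero locus in a smooth scheme, nor even quasi-projective.
\end{rmk}

\begin{rmk}
We do not treat $p=2$. In that case $\GW(k)=\bZ$, while the split and the non-split node have opposite $\eps$-factors, so no formula in terms of $\GW(k)$ can hold. An invariant of Arf type is needed, as in \cite{Ta}. We do not know how to define it for a general $X$ in mixed characteristic.
\end{rmk}

\subsection{Contents of this work}

\sssec{}
Duality leaves only a sign to be found, and a sign is detected modulo $4$. Now, the Euler characteristic of a perfect module over the $2$-adic sphere spectrum, equipped with an automorphism, records the determinant modulo $4$. We therefore work with \'etale sheaves of spectra. Over $k$, traces then take values in a completion of $\GW(k)$.

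\sssec{}
In equal characteristic, conductors and $\eps$-factors are ranks and determinants of local Fourier transforms. As a substitute in mixed characteristic, we construct a natural morphism
$$c_V:V\to V(1)[1]$$
for every lisse sheaf $V$ on $\eta$. Let $\sA(V)$ be the residue of its trace. We compute $\sA$ twice. Theorem \ref{thm:local} expresses it through $\dimtot V$ and $\eps_0(V,\psi)$. Theorem \ref{thm:trace} expresses it through $e(X/S)$ when $V$ is the vanishing cohomology of $X$.

\sssec{}
The link between the two computations is Proposition \ref{prop:sym}. Suppose that $X_1$ and $X_2$ are regular divisors in smooth $S$-schemes, with suitably normalized equations $t_1$ and $t_2$. Then $X_1\times_SX_2$ is a divisor in each of the hypersurfaces $xt_1+(1-x)t_2=0$, $x\in\bA^1$, and all of these are regular along it. By homotopy invariance, an operator defined from the equation of $X_1$ can be computed from the equation of $X_2$. We take for one of the two schemes the spectrum of the integers of a finite extension of $K$.

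\sssec{}
Several ideas are borrowed. Testing the localized intersection product against finite extensions of $K$ goes back to \cite{KS,BP24,BP25}. The defect of the K\"unneth formula underlies the localized characteristic classes of \cite{AS,YZ}, and the action of $H^1(\bG_m)$ on it appears in \cite{BRTV}. The class $\loc(\xi)$ of Section \ref{sec:proof} is a form of cosection localization \cite{KL}. For a wild character, $c_V$ refines Kato's conductor with differential values \cite{Ka}, and Theorem \ref{thm:local} is in the spirit of \cite{He}. For the relation between quadratic Euler characteristics and determinants of cohomology, see \cite{PP}.

\subsection{Outline}
\begin{itemize}
\item Section \ref{sec:prelim} sets up sheaves of spectra and computes their cohomology in low degrees.
\item Section \ref{sec:defect} introduces operators on the K\"unneth defect and proves their symmetry.
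\item Section \ref{sec:c} constructs $c_V$, and Section \ref{sec:local} computes its trace.
\item Section \ref{sec:e} defines the quadratic Bloch number.
\item Section \ref{sec:proof} proves the trace formula and deduces Theorem \ref{thm:main}.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

This section fixes the coefficients and gathers the facts on local fields that we need.

\subsection{Sheaves of spectra}

\sssec{}
Let $\bF$ be a finite field of characteristic $2$ and $W=W(\bF)$. Let $\Lambda$ be the finite \'etale extension of the $2$-complete sphere spectrum with $\pi_0\Lambda=W$, so that $\pi_1\Lambda=\bF$. We enlarge $\bF$ tacitly when more roots of unity of odd order are needed.

A \emph{sheaf} is a $2$-complete \'etale hypersheaf of $\Lambda$-modules. By the rigidity theorem of \cite{Ba}, sheaves on the schemes considered here are the same as $\Lambda$-modules in the $2$-completed \'etale motivic stable category. Thus they carry the six operations and receive a realization functor from motivic spectra, compatible with $\otimes$, $f^*$ and $f_!$. We write $\bG$, $\bT=\bG[1]$ and $\Th(E)$ for the realizations of $(\bG_m,1)$, of its suspension and of the Thom space of a vector bundle. We put $M(Y):=\pi_0\Gamma(Y,M)$.

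\sssec{}
We call $\cF$ \emph{constructible} if $\cF/2$ is bounded below and the reduction $\cF\otimes_\Lambda\bF$ is a bounded constructible complex. Such a sheaf is called lisse, tame or universally locally acyclic (ULA) if its reduction is.

The $\Lambda$-module $\bF$ has finitely many cells in each degree, and the six operations have finite cohomological dimension on $2$-torsion sheaves. Hence reduction commutes with these operations on constructible sheaves. It is also conservative on them. Consequently the constructibility theorems, biduality, the dualizability of lisse sheaves, absolute purity \cite{ILO} and the K\"unneth formulas for ULA sheaves \cite{LZ} all hold in our setting. Indeed, each says that an object is constructible or that a natural map is an equivalence.

For a lisse sheaf $V$ over a field, $\rk V$, $\det V$, $\dimtot V$ and $\eps_0(V)$ refer to the virtual representation $V\otimes_\Lambda W[1/2]$.

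\sssec{}
A unit $a$ on $Y$ defines $[a]\in\bG(Y)$ and $\ang a\in\Lambda(Y)$. Over a field they satisfy the relations of Milnor--Witt K-theory \cite{Mo}, in particular
$$[ab]=[a]+\ang a[b],\qquad \ang a^2=1,\qquad [-a][a]=0,\qquad \ang a[a]=\ang{-1}[a].$$
If $i$ is the zero scheme of a function $t$, the boundary of $[t]$ gives a map $i^*\cN\to i^!\cN\otimes\bT$. We say that $\cN$ is \emph{pure along $t$} if this is an equivalence. In that case there is a residue map $\Gamma(Y[1/t],\cN\otimes\bG)\to\Gamma(\{t=0\},\cN)$, which sends $[t]x$ to the restriction of $x$.

\begin{lem}\label{lem:purity}
Let $t,z_1,\dots,z_m$ be part of a regular system of parameters at a point of a regular scheme. If $\cN$ is lisse and tame on each stratum of $z_1\cdots z_m=0$, including the open one, then it is pure along $t$ at that point.
\end{lem}

\begin{proof}
Reduce to $\bF$-coefficients and localize strictly. The tame fundamental groups of the strata are then abelian, so simple tame sheaves have monodromy of odd order. Hence $\cN$ lies in the thick subcategory generated by direct images of constant sheaves on Kummer covers of the closed strata. On each of these regular schemes $t$ defines a regular divisor, and absolute purity applies.
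\end{proof}

\sssec*{Convention}
We write $x\doteq y$ if $x=uy$ for some $u\in\{\pm1,\pm\ang{-1}\}$ which depends only on the dimensions of the schemes and bundles involved. Such factors come from permuting spheres. Whenever one matters, we determine it on an example.

\subsection{Cohomology in low degrees}

\sssec{}
Over a field $F$, an element of $\Lambda(F)$ has a rank in $W$, and an element of rank zero has a \emph{leading term} in $H^1(F,\pi_1\Lambda)=H^1(F,\bF)$. For $F=k$ the descent spectral sequence gives
$$R_k:=\Lambda(k)=\Lambda(S)=W\oplus\bF\nu,\qquad \nu^2=0.$$
Let $\eu(V)$ be the trace of the identity of a lisse sheaf $V$. The Euler characteristic of perfect $\Lambda$-modules is additive, so it induces a homomorphism
$$\lambda:W^\times=K_1(\Lambda)\to\pi_1\Lambda=\bF.$$
Restricting to one Galois automorphism at a time, we see that
\begin{equation}\label{eq:eu}
\eu(V)-\rk V\ \text{ has leading term }\ \lambda\circ\det V.
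\end{equation}
The map $\lambda$ kills squares and roots of unity of odd order. Moreover $\lambda(-1)=1$, because the transposition of two points gives the Hopf map.

\sssec{}
The Euler characteristic of $F(\sqrt u)/F$ is $\ang2+\ang{2u}$, see \cite{Ho}. So the leading term of $\ang u-1$ is the Kummer class of $u$. Define $\kappa:k^\times\to\bF_2$ by $\leg u=(-1)^{\kappa(u)}$. Then $\GW(k)$ embeds in $R_k$ by
$$e\mapsto\rk e+\kappa(\det e)\nu.$$
From $\eu(\bT)=\ang{-1}$ we get $\lambda(q)=\kappa(-1)$.

\sssec{}
Purity gives $\bG(K)=\bG(S)\oplus[\pi]R_k$. Let $\partial=\partial_K:\bG(K)\to R_k$ be the residue. As $\bG(S)=\bG(k)$, the classes $[a]$ and $\ang a$ depend only on $a$ modulo $1+\fm$. We have
\begin{equation}\label{eq:res}
\partial[u\pi^v]=v+\bigl(v\,\kappa(u)+\lfloor v/2\rfloor\kappa(-1)\bigr)\nu,
\qquad
\partial([a]\,y)=\bar y(a)\,\nu .
\end{equation}
Here $u\in\cO^\times$, $v\geq0$, and $y\in\Lambda(K)$ has rank zero and leading term $\bar y$, viewed as a character of $K^\times$. The first formula follows from the Milnor--Witt relations. The second is the description of the reciprocity map by cup product.

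\subsection{Ramified extensions and tame sheaves}

\sssec{}\label{ss:a}
Let $L/K$ be separable and totally ramified, with uniformizer $\pi_L$. Put
$$t_L(z):=\pi\prod_\sigma\Bigl(1-\frac z{\sigma\pi_L}\Bigr)\in\cO[z],\qquad a=a_{L/K}:=-t_L'(\pi_L),$$
where $\sigma$ runs over the $K$-embeddings of $L$. The zero scheme of $t_L$ is $S_L=\Spec\cO_L$, and $a$ generates the different. The residue theorem for $dz/(z\,t_L)$ gives
\begin{equation}\label{eq:a}
\Tr_{L/K}\bigl(1/(a\pi_L)\bigr)=1/\pi .
\end{equation}
Read modulo $\cO$, this characterizes $a$ modulo $1+\fm_L$ among generators of the different. Hence $a_{L/K}$ is multiplicative in towers, modulo principal units.

\begin{lem}\label{lem:transfer}
Let $\tr$ be the transfer from $L$ to $K$. Then $\partial_K\tr(\ang a\xi)=\partial_L\xi$ for all $\xi\in\bG(L)$.
\end{lem}

\begin{proof}
The $W$-module $\bG(L)$ is spanned by the image of $K_1^{MW}(L)$, so we may take $\xi$ in this group. Its residue is then determined by the valuation of its image in $L^\times$ and by the second residue of its image in the Witt group. On these images, the transfer is the norm and the Scharlau transfer along the trace \cite{Ho}.

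The norm preserves valuations. If $u$ is a unit, then $\cO_L$ is self-dual for the form $\Tr(uxy/a)$, so this form has second residue zero. For the form $\Tr(uxy/a\pi_L)$, the dual of $\fm_L$ is $\cO_L$, and the second residue is $\ang{\bar u}$ by \eqref{eq:a}.
\end{proof}

\sssec{}\label{ss:tame}
The point $\pi\in\bG_m(K)$ identifies the tame Galois group $\Gamma$ of $K$ with the tame fundamental group of $\bG_{m,S}$, hence with that of $\bG_{m,k}$. The cohomology of tame sheaves on these three schemes is that of $\Gamma$. So a tame lisse sheaf $T$ on $\eta$ extends canonically to a sheaf $\cT$ on $\bG_{m,S}$. Its two extensions $\cT_!$ and $\cT_*$ to $\bA^1_S$ are ULA over $S$, and the direct image of $\cT_!$ on $S$ is zero. If $L/K$ is totally ramified, the point $\pi_L$ likewise attaches a sheaf $\cT$ on $\bG_{m,S}$ to each tame lisse sheaf $T$ on $\Spec L$.

Recall also that $\Gamma$ has trivial center, and that the absolute Galois group is a semidirect product $P\rtimes\Gamma$, where $P$ is the wild inertia group.

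\section{The K\"unneth defect}\label{sec:defect}

In this section we attach an operator to an equation of a regular divisor. We then show that, on a product, the operators coming from the two factors agree.

\subsection{Definition and first properties}

\sssec{}
For $g:Y\to S$ let $\sK_Y=g^!\Lambda$ and $D=\mathcal Hom(-,\sK_Y)$. For constructible sheaves $\cF$ on $Y_1$ and $\cG$ on $Y_2$, we define two sheaves on $Y_1\times_SY_2$:
$$\cF\boxtimes^!\cG:=D(D\cF\boxtimes D\cG),\qquad
\Delta(\cF,\cG):=\coFib(\cF\boxtimes\cG\to\cF\boxtimes^!\cG).$$
The sheaf $\Delta(\cF,\cG)$ vanishes wherever $\cF$ or $\cG$ is ULA over $S$, in particular on the generic fiber. Its formation commutes with smooth pullback and with proper pushforward.

\sssec{}
Let $U$ be lisse on $\eta$, so that $D(j_!U)=j_*U^\vee$. Then $j_*U^\vee\boxtimes^!\cG=j_*(U^\vee\otimes\cG_\eta)$. On the special fiber we get
\begin{equation}\label{eq:DeltaPhi}
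\Delta(j_*U^\vee,\cG)=(U^\vee\otimes\Phi\cG)^{hI},
\end{equation}
compatibly with proper pushforward. Here $\Phi$ is the functor of vanishing cycles and $I$ is the inertia group. A constructible sheaf $F$ on $S$ has a natural map $F\to j_!\Phi F$ with lisse fiber. Hence, for $F$ and $G$ on $S$,
\begin{equation}\label{eq:DeltaMap}
\Gamma\bigl(S,\Delta(DF,G)\bigr)=\Map(\Phi F,\Phi G).
\end{equation}

\sssec{}\label{ss:ev}
Since $\Delta(DF,F)$ is supported at $s$, the boundary map and the evaluation give
$$\Gamma\bigl(S,\Delta(DF,F)\otimes\bG\bigr)\to\Gamma_s(S,DF\otimes F\otimes\bT)\to\Gamma_s(S,\bT)=\Gamma(s,\Lambda).$$
Under \eqref{eq:DeltaMap}, this map is $\doteq\partial\circ\Tr$ on $\pi_0$. Indeed, for $F=j_!U$ the K\"unneth map is $j_!\mathcal End(U)\to j_*\mathcal End(U)$ and the claim is clear. The general case follows by applying the naturality of evaluation to $F\to j_!\Phi F$.

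\subsection{The operator of an equation}

\sssec{}\label{ss:nabla}
Let $b:\cW\to\mathcal B$ be a morphism and $\cN$ a sheaf on $\cW$. For a locally closed $i:C\to\mathcal B$, write $\underline\Gamma_C=i_*i^!$ and
$$\nabla_C(\cN):=\coFib\bigl(\cN\otimes b^*\underline\Gamma_C\Lambda\to\underline\Gamma_{b^{-1}C}\,\cN\bigr).$$
These sheaves fit in localization triangles with respect to $C$. There are base change maps for pullbacks in $\cW$ and in $\mathcal B$. Classes in the cohomology of $C$ act on $\nabla_C(\cN)$, compatibly with base change.

Take for $b$ a function $h:\cW\to\bA^1_S$. Then $\nabla_0(\cN)$ measures the failure of purity along $h$. As $\nabla_{\bA^1}=0$, we have $\nabla_0(\cN)[1]=\nabla_{\bG_m}(\cN)$. Multiplication by $[h]$ thus defines
$$\theta_h:\nabla_0(\cN)\to\nabla_0(\cN)\otimes\bG .$$

\begin{defn}
A \emph{thickening} is a triple $(\cX,t,\cF)$ of one of the following two kinds.
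\begin{enumerate}
\item $\cX$ is smooth over $S$, $t$ is a function that cuts out a regular divisor, and $\cF=\Lambda$.
\item $\cX=\bA^1_S$ and $t=t_L$ as in Section \ref{ss:a}, and $\cF$ is $\cT_!$ or $\cT_*$ for a tame lisse sheaf $T$ on $\Spec L$.
\end{enumerate}
A closed point $y$ of the special fiber of $\{t=0\}$ is \emph{good} if either $dt\neq0$ in $\Omega_{\cX/S}\otimes k(y)$, or $t\equiv\pi$ modulo $\fm_y^2$.
\end{defn}

In case (2) we have $t_L(0)=\pi$. So the only such point is good, and it remains good when $\cX$ is replaced by the stratum $z=0$.

\sssec{}
Let $i$ be the inclusion of $\{t=0\}$. By Lemma \ref{lem:purity}, $\cF_0:=i^*\cF=i^!\cF\otimes\bT$. In case (2) this is $j_!T$ or $j_*T$ on $S_L$. Since $\cF$ is ULA, $\cG\boxtimes\cF=\cG\boxtimes^!\cF$ for every constructible $\cG$ on an $S$-scheme $Y$. Therefore
$$\Delta(\cG,\cF_0)=\nabla_0(\cG\boxtimes\cF)\otimes\bT .$$
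So a thickening defines operators $\theta_{t}$ and $\theta_{-t}$ on $\Delta(\cG,\cF_0)$, and likewise on $\Delta(\cF_0,\cG)$. They are natural in $\cG$, local on $Y$ and compatible with proper pushforward in $Y$.

\begin{prop}\label{prop:sym}
Let $(\cX_1,t_1,\cF_1)$ and $(\cX_2,t_2,\cF_2)$ be thickenings. Let $Z_i$ be a closed subset of the special fiber of $\{t_i=0\}$ whose closed points are all good. Then $\theta_{t_1}$ and $\theta_{-t_2}$ are homotopic on the restriction of $\Delta(\cF_{1,0},\cF_{2,0})$ to $Z_1\times_sZ_2$.
\end{prop}

\begin{proof}
Let $\cN=\cF_1\boxtimes\cF_2$ and $b=(t_1,t_2):\cX_1\times_S\cX_2\to\bA^2$. Up to the twist $\bT^{\otimes2}$, the sheaf in the statement is $\nabla_0(\cN)$. Put $h=t_1-t_2$ and
$$w:=xt_1+(1-x)t_2,\qquad x\in\bA^1 .$$
The function $h$ is a coordinate on each line $\ell_x=\{w=0\}\subset\bA^2$. For $x=0,1$ we have $\nabla_{\ell_x}(\cN)=0$, because $\cF_1$ and $\cF_2$ are ULA. So $[h]$ acts on $\nabla_{\ell_x\smallsetminus0}(\cN)=\nabla_0(\cN)[1]$. This action is $\theta_{t_1}$ for $x=0$ and $\theta_{-t_2}$ for $x=1$.

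Now work on $\cX_1\times_S\cX_2\times\bA^1$. We claim that $\cN$ is pure along $w$ at every closed point of $Z_1\times_sZ_2\times\bA^1$. By Lemma \ref{lem:purity}, it is enough to check that $w\notin\fm^2$ on the smallest stratum of $\cN$ through the point. This stratum is a product of smooth $S$-schemes. If the relative differential $x\,dt_1+(1-x)\,dt_2$ is nonzero, we are done. Otherwise both summands vanish, and goodness gives $xt_1\equiv x\pi$ and $(1-x)t_2\equiv(1-x)\pi$ modulo $\fm^2$. Then $w\equiv\pi$, which is not in $\fm^2$.

By the claim, the same construction applies to the family of lines $\{w=0\}\subset\bA^2\times\bA^1$. It yields an operator on the pullback of $\nabla_0(\cN)$ to $Z_1\times_sZ_2\times\bA^1$. The base change maps show that its restrictions to $x=0$ and $x=1$ are $\theta_{t_1}$ and $\theta_{-t_2}$. These agree by homotopy invariance.
\end{proof}

\section{A central operator on Galois representations}\label{sec:c}

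We define $c_V$ first for sheaves induced from tame ones. Proposition \ref{prop:sym} shows that it is natural, and so it extends to all lisse sheaves. We then derive explicit formulas.

\subsection{Green functions}

\sssec{}\label{ss:green}
Call a lisse sheaf on $\eta$ \emph{standard} if it is given as $V=g_*T$, where $g:\Spec L\to\eta$ and $\pi_L$ are as in Section \ref{ss:a} and $T$ is tame. Put $t=t_L$, and let $B$ be the henselization of $\bA^1_S$ at the origin of the special fiber. The sheaf $\cT_!$ is ULA and has zero stalk at that point. Hence $\Gamma(B_\eta,U^\vee\otimes\cT_!)=0$ for every lisse $U$ on $\eta$, and the residue along $t$ is an equivalence
\begin{equation}\label{eq:green}
\Map_{B_\eta[1/t]}(U,\cT_!\otimes\bG)\xrightarrow{\ \simeq\ }\Map(g^*U,T)=\Map(U,V).
\end{equation}
The \emph{Green function} $\sG_V$ is the preimage of the identity of $V$. On the punctured henselization of $B_\eta$ at the point $t=0$, it can be written uniquely as
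$$\sG_V=[t]\cdot\on{id}-c_V,\qquad c_V:V\to V\otimes\bG .$$
For instance, take $L=K$, $\pi_L=\pi$ and $T=\Lambda$. Then $t=\pi-z$ and $\sG_\Lambda=\ang\pi[1-z/\pi]$, so that
\begin{equation}\label{eq:c1}
c_\Lambda=[\pi].
\end{equation}

\begin{prop}\label{prop:central}
There is a constant $u_0\in\{\pm1,\pm\ang{-1}\}$ with the following properties.
\begin{enumerate}
\item Every morphism $\varphi:U\to V$ of standard sheaves satisfies $c_V\varphi=\varphi c_U$.
\item Let $U=g_*T$ be standard and let $G$ be constructible on $S$. The operator $\theta_t$ of $(\bA^1_S,t_L,(\cT^\vee)_*)$ acts on $\Gamma(S,\Delta(j_*U^\vee,G))=\Map(U,\Phi G)$ as precomposition with $u_0c_U$.
\end{enumerate}
\end{prop}

\begin{proof}
First consider the thickening $(\bA^1_S,t,\cT_!)$ attached to a standard $V$. As $\cT_!$ is ULA, we have $j_*U^\vee\boxtimes\cT_!=j_*(U^\vee\otimes\cT_!)$, and this sheaf has zero stalk at the closed point of $B$. So the sections of $\nabla_{\bG_m}(j_*U^\vee\boxtimes\cT_!)\otimes\bG$ form the left side of \eqref{eq:green}. Thus $\theta_{-t}$ sends $\varphi\in\Map(U,V)$ to the residue of $[-t]\sG_V\varphi$, up to the ordering of the two factors $\bG$. Since $[-t][t]=0$, the result is $u_0c_V\varphi$ for a universal $u_0$.

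The operator in (2) is natural in $G$. By Yoneda's lemma it is precomposition with some $\theta'_U:U\to U\otimes\bG$. Proposition \ref{prop:sym} gives $\varphi\theta'_U=u_0c_V\varphi$ for all $\varphi:U\to V$ with $V$ standard. The case $\varphi=\on{id}$ proves (2), and then (1) follows.
\end{proof}

\sssec{}
Let $V$ be any lisse sheaf on $\eta$. Since the Galois group is $P\rtimes\Gamma$, there is a totally ramified $L/K$ of $p$-power degree such that $g^*V$ is tame. The composite $V\to g_*g^*V\to V$ is multiplication by $\tr(1)\in\Lambda(K)$. This element has odd rank, hence it is a unit. So $V$ is a retract of a standard sheaf.

It follows that $c$ extends uniquely to a natural transformation on the homotopy category of all lisse sheaves. It depends only on $\pi$ and commutes with unramified base change. We set
$$\sA(V)=\sA_K(V):=\partial\Tr(c_V)\in R_k .$$
This is additive in direct sums, which is all the additivity that we shall use.

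\subsection{Induction}

\sssec{}
Let $g:\Spec L\to\eta$ be finite separable. A morphism $g_*V\to g_*V\otimes\bG$ is given by a kernel on $\Spec(L\otimes_KL)$. Its trace is the transfer of the trace of the diagonal component of the kernel. In the totally ramified case, we view $\Spec(L\otimes_KL)$ as the zero scheme of $t_L$ in $\bA^1_L$. Operators over $L$ are formed with the uniformizer $\pi_L$.

\begin{lem}\label{lem:kernel}
Let $g_*T$ be standard and $a=a_{L/K}$. The kernel of $c_{g_*T}$ is $[a]+\ang ac_T$ at $z=\pi_L$. At the other roots of $t_L$ it is the restriction of $-\ang a\sG_T$.
\end{lem}

\begin{proof}
The functor $g_*$ is also left adjoint to $g^*$. So $\sG_{g_*T}$ is a map $T\to\cT_!\otimes\bG$ on $B_L[1/t_L]$, whose residue is the identity at $\pi_L$ and zero at the other roots. Near $\pi_L$ we have $[t_L]=[a]+\ang a[\pi_L-z]$. Uniqueness gives $\sG_{g_*T}=\ang a\sG_T$, and the lemma follows.
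\end{proof}

\begin{cor}\label{cor:ind}
Let $V$ be lisse on $\Spec L$. If $L/K$ is totally ramified, then
$$\sA_K(g_*V)=\sA_L(V)+\partial_L\bigl(\ang a[a]\eu(V)\bigr).$$
If $L/K$ is unramified and $\pi_L=\pi$, then $\sA_K(g_*V)=\tr\sA_L(V)$.
\end{cor}

\begin{proof}
In the first case we claim that the diagonal component of $c_{g_*V}$ is $[a]+\ang ac_V$. By naturality we may assume that $V$ is standard, induced from an extension $M/L$. Apply Lemma \ref{lem:kernel} to $M/K$ and to $M/L$, and compare the two kernels on $\Spec(M\otimes_LM)$. The claim follows from $a_{M/K}\equiv a_{L/K}a_{M/L}$. Now use Lemma \ref{lem:transfer}. In the second case the diagonal component is $c_V$, by base change and naturality.
\end{proof}

\subsection{Tame sheaves and their wild twists}

\begin{lem}\label{lem:twist}
Let $T$ be a tame lisse sheaf on $\eta$.
\begin{enumerate}
\item $\sA(T)$ depends only on the restriction of $\cT$ to $\bG_{m,k}$, and not on the field $K$.
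\item Let $L/K$ be cyclic and totally ramified, with group $G$ of $p$-power order. If $\chi\neq1$ is a character of $G$, then $c_{\chi\otimes T}$ is multiplication by $c_\chi\in\bG(K)$, and
\begin{equation}\label{eq:cchi}
c_\chi|_L=[a]-\ang a\sum_{\sigma\neq1}\chi(\sigma)^{\pm1}[\pi_L-\sigma\pi_L].
\end{equation}
\end{enumerate}
Here $\chi$ also denotes the corresponding summand of $g_*\Lambda$, and the sign in the exponent is universal.
\end{lem}

\begin{proof}
The direct image of $\cT_!$ from $\bA^1_S$ to $S$ vanishes. So on $\{x\neq z\}\subset\bG_{m,S}\times\bA^1$ there is a unique map $\sG(x,z):\cT(x)\to\cT_!(z)\otimes\bG$ whose residue along $x-z$ is the identity. For $x=\pi$ it gives $\sG_T$.

Write $z=ux$ and let $u$ range in the henselization $H$ of $\bG_{m,S}$ at $1\in\bG_m(k)$. Tame sheaves have the same cohomology on $\bG_m\times H$ and on $\{u=1\}$. This identifies $\cT(z)$ with $\cT(x)$, and shows that
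\begin{equation}\label{eq:near}
\sG(x,z)=[x-z]-c(x)\quad\text{on }\bG_m\times(H\smallsetminus\{u=1\})
\end{equation}
for a unique $c:\cT\to\cT\otimes\bG$ on $\bG_{m,S}$. Thus $c_T=c(\pi)$. Write $\Tr c=\xi_0+[x]\xi_1$ with $\xi_0\in\bG(S)$ and $\xi_1\in R_k$. Then $\sA(T)=\xi_1$, which can be read off on the special fiber. This proves (1).

For (2), apply \eqref{eq:near} over $L$ with $x=\pi_L$ and $z=\sigma\pi_L$. This is allowed because $\sigma\pi_L/\pi_L\equiv1$ modulo $\fm_L$. The identification of $\cT(z)$ with $\cT(x)$ agrees with the descent datum of $g^*T$: the two differ by a central element of $\Gamma$. By Lemma \ref{lem:kernel}, the kernel of $c_{g_*g^*T}$ is $[a]+\ang ac_{g^*T}$ at $\sigma=1$, and it is $\ang a(c_{g^*T}-[\pi_L-\sigma\pi_L])$ at $\sigma\neq1$.

By naturality, $c_{\chi\otimes T}|_L$ is the sum of these components weighted by $\chi(\sigma)^{\pm1}$. The terms $c_{g^*T}$ cancel, and we are left with the scalar \eqref{eq:cchi}. Finally, restriction to $L$ is faithful, since $\tr(1)$ is a unit.
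\end{proof}

\section{The trace of the central operator}\label{sec:local}

This section compares $\sA(V)$ with the local constant of $V$, for an arbitrary lisse sheaf on $\eta$.

\subsection{The local formula}

\sssec{}\label{ss:norm}
Fix a nontrivial character $\psi_0$ of $\bF_p$. We say that $\psi$ is \emph{adapted to $\pi$} if $\bar\psi=\psi_0\circ\Tr_{k/\bF_p}$. For such a $\psi$, set
$$\fg:=-\sum_{x\in k}\bar\psi(x^2/2)=\leg{-1}\tau,\qquad \bar\eps(V):=(-1)^{\dimtot V}\eps_0(V,\psi).$$
By \cite[\S6]{De73}, $\bar\eps(V)$ is a unit of $W$ for $\bF$ large enough. Another adapted $\psi$ changes it by a $p$-power root of unity, which $\lambda$ ignores. Define $\ram V\in\bF_2$ by
$$\lambda(\det V(u))=\kappa(u)\ram V\qquad(u\in\cO^\times).$$

\begin{thm}\label{thm:local}
For every lisse sheaf $V$ on $\eta$,
$$\sA(V)=\dimtot V+\bigl(\lambda(\bar\eps(V))+\ram V\cdot\lambda(\fg)\bigr)\nu .$$
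\end{thm}

\begin{proof}
Let $\delta_K(V)\in R_k$ be the left side minus the right side, extended to formal differences of sheaves. We prove that it vanishes for all pairs $(K,\pi)$ at once. By \eqref{eq:c1}, $\delta_K(\Lambda)=0$.

\sssec*{Step 1: induction in rank zero}
Let $V$ be a formal difference of rank zero over $L$. We claim that $\delta_L(V)=0$ implies $\delta_K(g_*V)=0$. Recall that $\eps_0(g_*V,\psi)=\eps_0(V,\psi\circ\Tr)$, and that $\det g_*V$ is the restriction of $\det V$ to $K^\times$.

Suppose that $L/K$ is totally ramified. By \eqref{eq:a}, the character $\psi(\Tr(\,\cdot\,/a))$ is adapted to $\pi_L$. So $\bar\eps(g_*V)=\det V(a)\,\bar\eps(V)$, while $\dimtot$ and $\ram$ are unchanged. By Corollary \ref{cor:ind}, \eqref{eq:eu} and \eqref{eq:res}, $\sA$ changes by $\lambda(\det V(a))\nu$. Hence $\delta_K(g_*V)=\delta_L(V)$.

Suppose that $L/K$ is unramified of degree $N$. Then $\dimtot$ and $\ram$ are multiplied by $N$, and $\eps_0$ is unchanged. We have $\fg_L=\fg^N$ by Hasse--Davenport, and $\tr(m+b\nu)=Nm+((N-1)m+b)\nu$. Hence $\delta_K(g_*V)=\tr\delta_L(V)$.

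\sssec*{Step 2: characters of order $p$}
Let $T$ be tame and let $\chi$ be a ramified character of $p$-power order, of conductor $v\geq2$. Choose $x'=u'\pi^v$ such that $\chi(1+z)=\psi(z/x')$ for $z\in\fm^{v-1}$. The twisting formula of \cite{DH} and the stationary phase evaluation of the Gauss integral give, modulo $p$-power roots of unity,
\begin{equation}\label{eq:phase}
\bar\eps(\chi\otimes T)\equiv\bar\eps(\chi)^{\rk T}\det T(x'),\qquad
\bar\eps(\chi)\equiv q^{\lfloor v/2\rfloor}\Bigl(\leg{u'}\fg\Bigr)^{v-2\lfloor v/2\rfloor}.
\end{equation}

Assume now that $\chi$ has order $p$, with field $L$. Let $\chi(\sigma)=\psi_0(1)$ and $y=\pi_L-\sigma\pi_L$, and put $x=\pi N_{L/K}(\sigma\pi_L/\pi_L-1)$. Modulo principal units, we have $\pi_L-\sigma^b\pi_L\equiv by$ and $ay\equiv x$. So \eqref{eq:cchi} becomes
$$c_\chi=[x]-\ang x\sum_{b\in\bF_p^\times}\psi_0(\pm b)[b].$$
Let $\gamma=\sum_b\psi_0(\pm b)\kappa(b)\in\bF$. Then \eqref{eq:eu} and \eqref{eq:res} give
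\begin{equation}\label{eq:Achi}
\sA(\chi\otimes T)=\rk T\cdot\partial[x]+\bigl(\lambda(\det T(x))+\gamma\,(v\rk T+\ram T)\bigr)\nu .
\end{equation}
By the explicit reciprocity law \cite[XV, \S3, Proposition 5]{Se}, we may take $x'=\epsilon x$ for a universal sign $\epsilon$. Comparing \eqref{eq:phase} with \eqref{eq:Achi}, and using $\lambda(q)=\kappa(-1)$, we obtain
\begin{equation}\label{eq:beta}
\delta_K(\chi\otimes T)=\beta\,(v\rk T+\ram T)\,\nu,\qquad \beta:=\gamma+\kappa(\epsilon)+\lambda(\fg).
\end{equation}
The constant $\beta$ depends only on $k$.

\sssec*{Step 3: tame sheaves}
We show that $\beta=0$ and that $\delta_K(T)=0$ for $T$ tame. The constant $\eps_0(T,\psi)$ is a product of Gauss sums that depends only on $\cT|_{\bG_{m,k}}$. By Lemma \ref{lem:twist}(1), we may therefore assume that $K=k((\pi))$. We view $K$ as the local field of $\mathbb P^1_k$ at $y=\infty$, where $y=1/\pi$.

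Let $C\to\mathbb P^1_k$ be the cover $x^p-x=y$. Let $G$ be its group and $L$ its local field at infinity, with $\pi_L=1/x$. Let $\cK$ be the pullback of $\cT$ to $C$, extended by zero. Then
$$\Gamma(C_{\bar k},\cK)=\bigoplus_{\chi\in\widehat G}H_\chi,\qquad H_\chi:=\Gamma_c(\bG_{m,\bar k},\chi\otimes\cT).$$
The Lefschetz--Verdier formula, a formal consequence of the K\"unneth formula \cite{LZ}, computes the trace of $\sigma\in G$ on this object as follows. One regards the identity of $\cK$ as a section of $D\cK\boxtimes\cK$ on $C\times_kC$ supported on the diagonal, with $D$ taken over $k$. One restricts it to the graph of $\sigma$, evaluates and integrates.

For $\sigma\neq1$, the graph meets the diagonal only at $(\infty,\infty)$. Henselize at this point, with the first factor replaced by $S_L$. By the definition of the Green function, the section is then the boundary of $\sG_{g^*T}$, up to a fixed unit. Hence
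$$\Tr\bigl(\sigma,\Gamma(C_{\bar k},\cK)\bigr)=u\,\partial_L\Tr\sG_{g^*T}(\sigma\pi_L)=-u\,\partial_K\Tr(\sigma\circ c_{g_*g^*T}),$$
where $u\in R_k^\times$ is independent of $T$ and $\sigma$. The second equality follows from Lemmas \ref{lem:kernel} and \ref{lem:transfer}. By Fourier inversion on $G$, the element $\eu(H_\chi)+u\sA(\chi\otimes T)$ does not depend on $\chi$.

Fix $\chi\neq1$; its conductor is $v=2$. For $T=\Lambda$ we have $\eu(H_\chi)-\eu(H_1)=-\ang{-1}$, while \eqref{eq:Achi} gives $\sA(\chi)-\sA(\Lambda)=\ang{-1}$. So $u=1$. For every $T$, we conclude that
$$\sA(\chi\otimes T)-\sA(T)=\eu(H_1)-\eu(H_\chi).$$
Apply the Grothendieck--Ogg--Shafarevich formula and the product formula \cite{La} to $(\chi-1)\otimes\cT$ and the form $d\pi$. The point $y=0$ does not contribute, because $C$ splits there. So $H_1-H_\chi$ has rank $\dimtot((\chi-1)\otimes T)$ and Frobenius determinant $\bar\eps((\chi-1)\otimes T)$. By \eqref{eq:eu} and \eqref{eq:beta},
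$$\delta_K(T)=\delta_K(\chi\otimes T)=\beta\ram T\cdot\nu .$$

It remains to test one sheaf with $\ram T=1$. Take $T=g_*\Lambda$ for $L=K(\sqrt\pi)$ and $\pi_L=\sqrt\pi$. Then $a=2\pi_L$, and Corollary \ref{cor:ind} gives $\sA(T)=1+\ang{-2}$. On the other hand $\bar\eps(T)=\leg{-2}\fg$. Thus $\delta_K(T)=0$ and $\beta=0$.

\sssec*{Step 4: characters of order $p^m$}
Let $\chi$ cut out a totally ramified extension $L/K$ with group $G$ of order $p^m$. We show by induction on $m$ that $\delta_K(\chi\otimes T)=0$ for $T$ tame. The cases $m\leq1$ are done. Let $K_1$ be the fixed field of the subgroup $G[p]$ of order $p$. Apply Step 1 to $(\chi-1)\otimes T$ over $K_1$. With the induction hypothesis, this gives
$$\sum_\xi\delta_K(\chi\xi\otimes T)=0,$$
where $\xi$ runs over the characters of $G/G[p]$.

All the terms are equal. Indeed, $\xi$ has smaller conductor than $\chi$, so \eqref{eq:phase} does not change. Next, if $\sigma\notin G[p]$, then $G[p]$ lies deeper than $\sigma$ in the ramification filtration. So $[\pi_L-\sigma\pi_L]$ is constant on the coset $\sigma G[p]$. Hence only $G[p]$ contributes to \eqref{eq:cchi}, and $c_{\chi\xi}=c_\chi$. As the number of terms is odd, each of them is zero.

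\sssec*{Step 5: the general case}
Suppose first that $P$ acts on the homology of $V$ through a cyclic group. For each character of $P$ that occurs, its stabilizer defines a tame extension $K_i/K$. By the splitting in Section \ref{ss:tame}, the character extends over $K_i$ to a character $\chi_i$ as in Step 4. Let $T_i$ be the tame sheaf of $P$-invariants of $\chi_i^{-1}\otimes V|_{K_i}$. Taking one character in each Galois orbit, we get a map $\bigoplus g_{i*}(\chi_i\otimes T_i)\to V$. It is an isomorphism on homology, hence an equivalence. The sheaves $g_{i*}T_i$ are tame, so Steps 1, 3 and 4 give $\delta_K(V)=0$.

In general, let $G$ be the group of a finite Galois extension over which $V$ is tame. Call a subgroup \emph{small} if its Sylow $p$-subgroups are cyclic. This depends only on its smallest normal subgroup of $2$-power index. By a theorem of Dress \cite[Chapter 5]{Be}, the Burnside ring of $G$ localized at $2$ contains an element with mark $1$ on the small subgroups and $0$ on the others. So there are an odd integer $N$ and finite $G$-sets $Y,Y'$ with small stabilizers such that $N+|Y^H|=|Y'^H|$ for all small $H$.

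Every extension of a cyclic group by a $2$-group is small. Conlon's theorem (\emph{loc.\ cit.}) therefore gives an isomorphism $\bZ_2^N\oplus\bZ_2[Y]\simeq\bZ_2[Y']$. Maps of permutation modules are combinations of pullbacks and transfers, so this isomorphism lifts to an equivalence $\Lambda^N\oplus\Lambda[Y]\simeq\Lambda[Y']$. Tensor it with $V-\rk V\cdot\Lambda$. The projection formula, Step 1 and the previous case give $N\delta_K(V)=0$, whence $\delta_K(V)=0$.
\end{proof}

\section{The quadratic Bloch number}\label{sec:e}

We return to the scheme $X$ of Section \ref{hyp}. It is locally a hypersurface in a smooth scheme. We make this global up to homotopy, and use the result to define $e(X/S)$.

\subsection{Presentations}

\begin{defn}
A \emph{presentation} of $X$ consists of the following data.
\begin{enumerate}
\item A smooth map $\rho:\tilde X\to X$ of some relative dimension $r$, with $\tilde X$ affine, such that $\tilde Z:=\rho^{-1}Z\to Z$ is a composite of torsors under vector bundles.
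\item An embedding of $\tilde X$ as a Cartier divisor in a smooth $S$-scheme $\cX$. Let $\cL$ be its conormal sheaf.
\item An isomorphism $\phi:\cL^{\otimes q}\to\cO_{\tilde X}$ with the following property. If $t$ is a local equation of $\tilde X$ at a closed point $z\in\tilde Z$, and $t\equiv\gamma\pi$ modulo $\fm_z^2$, then $\phi(t^{\otimes q})(z)=\gamma^q$.
\end{enumerate}
\end{defn}

In (3), there is a unique such $\gamma\in k(z)^\times$, because $t\notin\fm_z^2$ and $dt$ vanishes at $z$. We take a $q$-th power because it is $\gamma^q$ that we can prove to be a regular function on $\tilde Z$; compare \cite[Lemma 5.1.1]{KS}.

\begin{lem}
Presentations exist.
\end{lem}

\begin{proof}
As $X$ is regular and separated, there is an affine scheme $X_1$ which is a torsor under a vector bundle on $X$, see \cite[Proposition 4.4]{We}. Replacing $X_1$ by the total space of a suitable vector bundle, we may assume that its cotangent complex has the class of a free module in $K_0$. Its conormal bundle in an affine space is then stably free, and it becomes free after adding coordinates. So $X_1$ is cut out by a regular sequence $f_1,\dots,f_m$ in an affine open subset $Q$ of an affine space over $S$. Let $Z_1$ be the preimage of $Z$.

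At a closed point $z\in Z_1$, the $f_i$ are independent in $\fm_z/\fm_z^2$, and the kernel of $\fm_z/\fm_z^2\to\Omega_{Q/S}\otimes k(z)$ is spanned by $\pi$. Hence the kernel of $(df_i):\cO^m_{Z_1}\to\Omega_{Q/S}|_{Z_1}$ is a line subbundle $\cL$. Lift a local generator $y=(y_i)$ of $\cL$ to $Q$ and put $F=\sum y_if_i$. Then $F\equiv\gamma(z)\pi$ modulo $\fm_z^2$, with $\gamma(z)\neq0$.

Let $\varphi$ be the $\cO$-linear lift of Frobenius that raises the coordinates to the $q$-th power. The map $F\mapsto\pi^{-1}(\varphi(F)-F^q)(z)$ is additive on $\fm_z$, kills $\fm_z^2$ and sends $\gamma\pi$ to $\gamma^q$. So $\gamma^q$ is a regular function on $Z_1$, and $y^{\otimes q}\mapsto\gamma^q$ defines a trivialization $\phi$ of $\cL^{\otimes q}$.

Replace $Q$ by an affine \'etale neighborhood of $Z_1$ to which $(\cL,\phi)$ extends. Choose sections $\kappa_1,\dots,\kappa_m$ of $\cL$ that give a retraction $\cO^m\to\cL$ over $Z_1$. Let $\mathsf s$ be the tautological section on the total space of $\cL^{-1}$, and consider there the scheme $\{f_i=\mathsf s\kappa_i\}$. It is smooth along its divisor $\tilde X:=\{\mathsf s=0\}$, by the Jacobian criterion. Let $\cX$ be its smooth locus. The conormal sheaf of $\tilde X$ is $\cL$. The equation $t=\mathsf sy$ is congruent to $F$ modulo $\fm_z^2$, which gives (3).
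\end{proof}

\subsection{The Koszul form}

\sssec{}
Let $\mathrm{KQ}$ be the motivic spectrum of hermitian K-theory over $\bZ[1/2]$. On regular schemes it represents the Grothendieck--Witt groups $\GW^{[i]}$, with supports and with twists by line bundles. Its Thom classes are Koszul complexes \cite{LR,BW}. It has Gysin maps for local complete intersections, given by the fundamental classes of \cite{DJK}.

\sssec{}\label{ss:e}
Fix a presentation. The bundle $\cE:=\ker(\Omega_{\cX/S}|_{\tilde X}\to\Omega_{\tilde X/X})$ has rank $d$ and sits in an exact sequence
$$0\to\cL\to\cE\to\rho^*\Omega_{X/S}\to0 .$$
The resulting section of $\cE\otimes\cL^{-1}$ vanishes exactly on $\tilde Z$. Its Koszul complex carries a form with values in $\rho^*\omega^{-1}\otimes\cL^{d-1}[d]$, where $\omega=\omega_{X/S}$. Tensor the complex with $\rho^*\omega\otimes\cL^{(q-1)(d-1)/2}$ and apply $\phi$. This gives a class in
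$$\GW^{[d]}_{\tilde Z}(\tilde X,\rho^*\omega)\simeq\GW^{[d]}_Z(X,\omega).$$
We define $e(X/S)$ as its image under the Gysin map to $\GW^{[1]}_s(S)\simeq\GW(k)$. The last isomorphism is d\'evissage with respect to $\pi$. The fundamental class of $f$ is only needed after pullback to $\tilde X$, where it is given by the embedding in $\cX$.

\sssec{}\label{ss:odp}
The conventions for ordering shifts and determinant lines affect $e(X/S)$ by a factor $\pm\ang{\pm1}$ which depends on $d$ and $r$. We fix them on one example. Put $m=\lfloor d/2\rfloor$ and let $X_d\subset\bA^d_S$ be given by
$$\pi=x_1x_2+\dots+x_{2m-1}x_{2m}\quad\bigl(+\,x_d^2/2\ \text{ if $d$ is odd}\bigr).$$
Take $\tilde X=X_d\times\bA^r\subset\bA^{d+r}_S$. The section has a simple zero at the origin of $X_d$. We require that $e(X_d/S)=\ang{(-1)^m}$, the class of the Hessian determinant.

\begin{lem}\label{lem:e}
The rank of $e(X/S)$ is $(-1)^d\Bl(X/S)$. Replacing $\pi$ by $u\pi$ multiplies $e(X/S)$ by $\ang u^d$.
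\end{lem}

\begin{proof}
The complex above is $\rho^*L\Lambda^d\Omega_{X/S}$ twisted by a power of $\cL$. A torsion line bundle acts trivially on $G_0(\tilde Z)\otimes\bQ$, which gives the first claim. Replacing $\pi$ by $u\pi$ multiplies $\phi$ by $u^{-q}$, hence the form by $\ang u^{d-1}$. D\'evissage contributes one more factor $\ang u$.
\end{proof}

That $e(X/S)$ does not depend on the presentation is a consequence of Theorem \ref{thm:trace} below.

\section{Proof of the $\eps$-factor formula}\label{sec:proof}

We now compute $\sA$ on vanishing cohomology and combine the answer with Theorem \ref{thm:local}.

\subsection{The trace formula}

\sssec{}
Let $V_X:=\Gamma(Z_{\bar s},\Phi\Lambda_X)$, a lisse sheaf on $\eta$. Choose a compactification $\bar X$ of $X$ over $S$. Let $\cK$ be the extension by zero of $\Lambda_X$, and put $M=f_!\Lambda$. The sheaf $\cK$ is ULA outside the disjoint closed subsets $Z$ and $\bar X_s\smallsetminus X_s$. In particular $V_X$ is a direct summand of $\Phi M$.

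\begin{thm}\label{thm:trace}
We have $\sA(V_X)=(-1)^n\ang{-1}^d\,e(X/S)$ in $R_k$.
\end{thm}

\begin{proof}
Fix a presentation of $X$. The argument has five steps.

\sssec*{Step 1: a geometric description of $c_{V_X}$}
Let $\cX'\to\cX$ be the $\bG_m$-torsor of local equations of $\tilde X$, and let $t$ be the tautological equation. Put $X'=\{t=0\}$, an affine scheme with a smooth map $\rho':X'\to X$. Let
$$Z':=\rho'^{-1}Z\cap\{\phi(t^{\otimes q})=1\}.$$
All closed points of $Z'$ are good for the thickening $(\cX',t,\Lambda)$. The map $Z'\to\tilde Z$ is a universal homeomorphism. So pullback along $Z'\to Z$ is fully faithful, and remains so after any base change.

For a constructible $\cG$ on $Y$, the sheaf $\Delta(\cG,\Lambda_X)$ is supported on $Y\times_SZ$. Restrict $\theta_{-t}$ to $Y\times_SZ'$ and descend it. We obtain an operator $\theta_X$ on $\Delta(\cG,\Lambda_X)$ which is natural in $\cG$ and compatible with proper pushforward in $Y$.

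For $F$ on $S$, \eqref{eq:DeltaPhi} gives $\Gamma(X,\Delta(DF,\Lambda_X))=\Map(\Phi F,V_X)$. We claim that $\theta_X$ acts on $\pi_0$ as postcomposition with $u_0c_{V_X}$. By naturality we may take $F=j_!U$ with $U$ standard. By Proposition \ref{prop:sym}, $\theta_X$ then equals the operator $\theta_{t_L}$ of the thickening of $j_*U^\vee$. The latter is defined on all of $\Delta(j_*U^\vee,\cK)$, and $\Map(U,V_X)$ is the summand of $\Map(U,\Phi M)$ supported on $Z$. By Proposition \ref{prop:central}(2), the operator is precomposition with $u_0c_U$. The naturality of $c$ proves the claim.

\sssec*{Step 2: the trace as an integral}
The identity of $\cK$ defines a section of $\Delta(D\cK,\cK)$. It is the sum of a part supported on $Z\times_sZ$ and a part supported on $(\bar X_s\smallsetminus X_s)^2$. Under \eqref{eq:DeltaMap}, the first part is the projector of $\Phi M$ onto $V_X$. By Step 1, $\theta_X$ sends it to $u_0c_{V_X}$ composed with this projector.

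The map of Section \ref{ss:ev} commutes with proper pushforward. Thus, up to $\doteq$, we obtain $\sA(V_X)$ as follows. Start from the identity section $\xi$ of $\sK_X\boxtimes^!\Lambda_X$, pass to $\Delta(\sK_X,\Lambda_X)$ and apply $\theta_X$. Then take the boundary, restrict to the diagonal, and apply
$$\textstyle\int:\Gamma_Z(X,\sK_X\otimes\bT)\to\Gamma_s(S,\bT).$$

\sssec*{Step 3: linearization}
We isolate the local part of this recipe. Let $h$ be a function on a scheme $\cW$, let $\cN$ be lisse, and let $\xi$ be a section of $\cN$ supported on $\{h=0\}$. Let $\iota:Y\to\{h=0\}$ be a map such that $\iota^*\nabla_0(\cN)$ is supported on a closed subset $Y_0$. Then $\theta_h(\xi)$ and the boundary map $\nabla_0(\cN)\otimes\bG\to\cN|_{h=0}$ define
$$\loc(\xi)\in\pi_0\Gamma_{Y_0}(Y,\iota^*\cN).$$
By the base change maps of Section \ref{ss:nabla}, this class is compatible with arbitrary pullbacks of such data.

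Take $\cW=X\times_S\cX'$, $h=-t$, $\cN=\sK_X\boxtimes\bT$, $Y=X'$ and $\iota=(\rho',\on{incl})$. Here $\sK_X$ is invertible, by absolute purity. Let $\xi$ be the pullback of the identity section; it is supported on $\iota(Y)$. By Step 2, $\sA(V_X)$ is obtained from $\loc(\xi)$ by restricting to $Z'$, descending to $Z$ and integrating. To make sense of this, we view $\loc(\xi)$ as a section of $\rho'^*\underline\Gamma_Z(\sK_X\otimes\bT)$.

Both $Y$ and $\cW$ are smooth over $X$, and the normal bundle of $\iota$ is $\cE^\vee$. So $\xi$ amounts to a map
\begin{equation}\label{eq:fund}
\Th(\cE^\vee)\to\rho'^*\sK_X\otimes\bT .
\end{equation}
Let $i$ be the inclusion of $X'$ in $\cX'$. Then $\iota^!\cN=i^!\bT$, and $\xi$ is the purity class of the divisor $t$. Hence \eqref{eq:fund} is $\doteq$ the fundamental class of $X/S$, as computed from $\cX'$.

Now deform $\cW$ to the normal bundle of $Y$, with parameter $x$. The class $\xi$ extends uniquely to a class supported on $Y\times\bA^1$. The function $h$ extends as $h/x$, which is smooth along $(Y\smallsetminus\rho'^{-1}Z)\times\bA^1$. By homotopy invariance, we may thus compute $\loc(\xi)$ on the total space of $\cE^\vee$, with its Thom class and the linear function $-dt$.

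As $X'$ is affine, $\cE$ is the pullback of the universal bundle on a Grassmannian $\on{Gr}$ over $S$, which we denote by the same letter. Apply $\loc$ to $Y=\cE\subset\cW=\cE\oplus\cE^\vee$ over $\on{Gr}$, with $-h$ the duality pairing. This produces a universal map
$$\alpha:\Th(\cE)\to\Th(\cE^\vee).$$
Our $\loc(\xi)$ is the composite of the localized Euler class of $(\cE,dt)$ with $\alpha$ and with \eqref{eq:fund}.

\sssec*{Step 4: comparison with the Koszul form}
Let $E$ be the realization of $\mathrm{KQ}$. The spectrum $\mathrm{KQ}$ is cellular and stable under base change \cite{RSO}, and its Betti realization is $\mathrm{KO}$ \cite{ARO}. So $E/2^m$ has finite locally constant homotopy sheaves, and $\Lambda/2^m\to E/2^m$ is an isomorphism on $\pi_0$ and $\pi_1$. Since $k$ has cohomological dimension one, $(E/2^m)(k)=R_k/2^m$.

Let $N$ be $\Lambda$, or $E$, or a sheaf on $S$ with finite locally constant homotopy sheaves. Then $N$ is pure along $\pi$. We can replace $\alpha$ by any map $\alpha':\Th(\cE)\to\Th(\cE^\vee)\otimes N$ on $\on{Gr}$ in the recipe of Step 3. This defines $\mathcal I(\alpha')\in N(k)$, linear in $\alpha'$ and natural in $N$. We have seen that $\mathcal I(\alpha)\doteq\sA(V_X)$.

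The Koszul complex of the zero section of $\cE$, twisted by $\det\cE$, defines such a map $\alpha_{\mathrm{Kos}}$ for $N=E$. On $X'$, the class that it produces differs from the pullback of the class of Section \ref{ss:e} by $\ang{\phi(t^{\otimes q})}^{d-1}$. This factor is $1$ on $Z'$. Hence $\mathcal I(\alpha_{\mathrm{Kos}})\doteq e(X/S)$.

Restrict both maps to the base point of $\on{Gr}$, where $\cE$ is trivial. Then $\alpha_{\mathrm{Kos}}\doteq1$, while $\alpha$ becomes an element of $R_k$ that depends only on $S$ and $d$. So there is $u_1\in R_k$, depending only on $S$ and $d$, such that $\alpha':=\alpha-u_1\alpha_{\mathrm{Kos}}$ vanishes at the base point.

Take $N=E/2^m$. The sheaf $\Th(\cE)^{-1}\otimes\Th(\cE^\vee)$ is invertible, with constant homology in degree $0$. Tensoring with it does not change the homotopy sheaves of $N$. Moreover $H^i(\on{Gr},\pi_jN)=H^i(S,\pi_jN)$ for $i\leq1$. Therefore $\alpha'$ lifts to the connective cover $N_{\geq2}$. But $N_{\geq2}(k)=0$, so $\mathcal I(\alpha')=0$ in $R_k/2^m$. As $m$ is arbitrary, we obtain
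$$\sA(V_X)=u_2\cdot e(X/S),$$
where $u_2\in R_k$ depends only on $S$, $\pi$, $d$ and $r$.

\sssec*{Step 5: the constant}
Take the scheme $X_d$ of Section \ref{ss:odp}, with $m=\lfloor d/2\rfloor$. Its vanishing cohomology has rank one and lies in degree $n$ \cite[Expos\'e XV]{SGA7}. It is $\bQ_2(-m)$ if $d$ is even. If $d$ is odd, it is the twist of $\bQ_2(-m)$ by the character of $K(\sqrt{2\pi})$. For this representation, $\bar\eps$ is $q^m$ in the first case and $q^m\leg{-1}\fg$ in the second. Theorem \ref{thm:local} gives $\sA(V_{X_d})=(-1)^n\ang{(-1)^{m+d}}$. Since $e(X_d/S)=\ang{(-1)^m}$, we find $u_2=(-1)^n\ang{-1}^d$.
\end{proof}

\subsection{Duality}

\begin{lem}\label{lem:square}
Let $V=H^*(X_{\bar s},\Phi)$. Then $\bar\eps(V)^2=\det V(-1)\,q^{d\dimtot V}$.
\end{lem}

\begin{proof}
Write $V=V'+V''$, where inertia is unipotent on $V''$ and $V'$ has no unipotent constituent. Decompose $\Phi$ and the nearby cycles $\Psi$ in the same way. The sheaf $\Psi[n]$ is perverse, with dual $\Psi[n](n)$, see \cite[\S4]{Il}. As $\Phi'=\Psi'$ is supported on the proper scheme $Z$, we get $V'^\vee=V'(n)$. The functional equation $\eps(V')\eps(V'^\vee(1))=\det V'(-1)$ then gives the formula for $V'$.

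Let $\mathsf N:\Psi''\to\Psi''(-1)$ be the monodromy operator. By absolute purity, the constant sheaf on $X$ is the intermediate extension of its generic restriction. So the perverse kernel of $\mathsf N$ is the constant sheaf on $X_s$, and $\Phi''$ is the coimage of $\mathsf N$. The dual of the coimage is the image of $\Psi''(n+1)\to\Psi''(n)$, which is $\Phi''(d)$. Hence $V''^\vee=V''(d)$. Since $\bar\eps(V'')=\det(\on{Frob},V'')$, the formula holds for $V''$ too.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $V=H^*_c(X_{\bar s},\Psi)-H^*_c(X_{\bar s},\bQ_\ell)$. The character of the Weil group on this virtual representation is rational and independent of $\ell$ \cite[\S6]{Mi}. So we may take $\ell=2$. By Lemma \ref{lem:e}, the right side of the theorem does not depend on $\pi$. So we may assume that $\psi$ is adapted to $\pi$.

Put $m=\dimtot V$ and $e=e(X/S)$, and compare Theorems \ref{thm:local} and \ref{thm:trace}. The ranks give $m=-\Bl(X/S)$. The coefficients of $\nu$ give
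\begin{equation}\label{eq:final}
\lambda(\bar\eps(V))+\ram V\cdot\lambda(\fg)=\kappa\bigl((-1)^{dm}\det e\bigr).
\end{equation}
Let $u$ be a non-square unit, and replace $(\pi,\psi)$ by the adapted pair $(u\pi,\psi(u\,\cdot))$. The left side of \eqref{eq:final} changes by $\lambda(\det V(u))=\ram V$. By Lemma \ref{lem:e}, the right side changes by $dm$. Thus $\ram V\equiv dm$ modulo $2$, and $\det V(-1)=\leg{-1}^{dm}$.

Since $\fg^2=\leg{-1}q$, Lemma \ref{lem:square} now says that $\bar\eps(V)=w\,\fg^{dm}$ with $w=\pm1$. Equation \eqref{eq:final} becomes $\lambda(w)=\kappa((-1)^{dm}\det e)$. This determines $w$, because $\lambda(-1)=1$. We conclude that
$$\eps_0(V,\psi)=(-1)^m\Bigl(\frac{(-1)^{dm}\det e}k\Bigr)\fg^{dm}=\Bigl(\frac{\det e}k\Bigr)(-\tau^d)^m .$$
Twisting by $\omega_{\mathsf t}$ multiplies this by $\mathsf t^m$.
\end{proof}

\end{document}
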